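\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\pw}{pw}
\DeclareMathOperator{\trunk}{trunk}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\conlength}{convol_1}
\DeclareMathOperator{\dist}{distor}
\newcommand{\wlin}{\omega_{\mathrm{lin}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title[Width of alternating links]{Width of alternating links via curves on a checkerboard surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The treewidth of a link is the least treewidth of any of its diagrams. It controls the running time of many algorithms on links, but lower bounds for it have been known only for special families. In this paper, we determine it up to a universal constant for every non-split alternating link.

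We prove that the treewidth of a reduced alternating diagram is comparable to the treewidth of the link, to the treewidth of its exterior, and to its conformal length. In particular, it is a lower bound for the distortion of an alternating knot, up to a constant. The lower bounds persist under connected sum with an arbitrary knot. We also determine the pathwidth and the trunk of every prime alternating link up to a constant. The proofs follow the Euler characteristic of a checkerboard surface through a sweepout of the exterior.
\end{abstract}

\maketitle

\section{Introduction}

Treewidth measures how far a graph is from being a tree. In \cite{MM03}, Makowsky and Mari\~no showed that the Jones and Kauffman polynomials can be computed quickly from a link diagram of small treewidth. Similar algorithms are now known for many invariants of links and of triangulated $3$-manifolds.

\begin{definition}
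A tree decomposition of a graph $\Gamma$ assigns a set of vertices, called a bag, to each node of a tree. The ends of each edge must lie in a common bag, and the bags containing a given vertex must form a nonempty subtree. The treewidth $\tw(\Gamma)$ is the least $k$ for which all bags can have size at most $k+1$. The pathwidth $\pw(\Gamma)$ is defined in the same way, with the tree required to be a path.

For a link $L$ with exterior $E(L)$, we write $\tw(L)$ and $\pw(L)$ for the minima over all diagrams of $L$. We write $\tw(E(L))$ and $\pw(E(L))$ for the minima over the dual graphs of all triangulations of $E(L)$. These may be finite or ideal, and need not be simplicial.
\end{definition}

Burton, and Makowsky and Mari\~no, asked whether $\tw(L)$ can be arbitrarily large. De Mesmay, Purcell, Schleimer and Sedgwick proved in \cite{dMPSS19} that it can. This leaves the problem of estimating $\tw(L)$ for a given link. For the crossing number, the basic result of this kind is Tait's conjecture, proved by Kauffman, Murasugi and Thistlethwaite: a reduced alternating diagram is minimal. We formulate the corresponding problem for treewidth as follows.

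\begin{question}\label{tait question}
Let $D$ be a reduced alternating diagram of $L$. Can $L$ have a diagram, or $E(L)$ a triangulation, of much smaller treewidth than $D$?
\end{question}

We show that the answer is no. The same argument applies to geometric invariants.

\begin{definition}
The conformal length of a rectifiable link $\beta\subset\mathbb{R}^3$ is
$$\conlength(\beta)=\sup_{x,r}\frac{\length(\beta\cap B(x,r))}{r}$$
\cite{GG12}. If $\beta$ is a knot, its distortion $\dist(\beta)$ is the supremum, over pairs of points of $\beta$, of the ratio of their distance along $\beta$ to their distance in $\mathbb{R}^3$ \cite{Gro83}. If $\beta$ is smooth and in Morse position, its trunk is the largest number of points in which it meets a transverse horizontal plane \cite{Oza10}. Each invariant is defined for a link type by taking the infimum over representatives.
\end{definition}

All links in this paper are tame and non-split, and all diagrams have a crossing. We write $a\lesssim b$ if $a\leq C(b+1)$ for a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

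\begin{theorem}\label{main tree}
Let $D$ be a reduced alternating diagram of $L$. Then
$$\tw(D)\asymp\tw(L)\asymp\tw(E(L))\asymp\conlength(L).$$
If $L$ is a knot, then $\dist(L)\gtrsim\tw(D)$.
\end{theorem}

The treewidth of a planar graph can be approximated within a constant factor in polynomial time \cite{ST94}. Hence, given $D$, the same is true of $\tw(L)$, $\tw(E(L))$ and $\conlength(L)$. For example, consider the weaving link, the closure of the $p$-strand braid $(\sigma_1\sigma_2^{-1}\sigma_3\cdots)^q$ with $p,q\geq3$. Its diagram is a cylindrical grid, so all three invariants have order $\min\{p,q\}$.

We call $L'$ a \emph{winding number one satellite} of $L$ if $L'$ lies in a tubular neighborhood of $L$, and each solid torus of this neighborhood contains a component of $L'$ that generates its first homology. Examples are $L$ itself and any connected sum $L\#K$.

\begin{theorem}\label{main satellite}
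Let $D$ be a reduced alternating diagram of $L$, and let $L'$ be a winding number one satellite of $L$. Then
$$\tw(L'),\ \tw(E(L')),\ \conlength(L')\ \gtrsim\ \tw(D).$$
If $L'$ is a knot, then also $\dist(L')\gtrsim\tw(D)$.
\end{theorem}

There is a parallel statement for pathwidth. Every prime alternating link has a reduced alternating diagram that is prime and twist-reduced \cite[Section 3]{Lac04}. We recall these terms in Section~\ref{tait graph}.

\begin{theorem}\label{main path}
Let $D$ be a reduced alternating diagram of $L$ that is prime and twist-reduced. Then
$$\pw(D)\asymp\pw(L)\asymp\pw(E(L))\asymp\trunk(L)\lesssim t(L),$$
where $t(L)$ is the tunnel number.
\end{theorem}

These comparisons fail for general knots. The torus knot $T_{p,q}$ has treewidth and trunk of order $\min\{p,q\}$, while its tunnel number is one and its exterior has bounded treewidth \cite{dMPSS19,Oza10}. We make no attempt to optimize constants, and we do not claim that $D$ is an exact minimizer.

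We now describe the earlier lower bounds. By \cite{dMPSS19}, a knot of treewidth $k$ has bridge number at most $4k+4$, or has an essential meridional planar surface with at most $8k+8$ boundary components. This gives large treewidth for torus knots and for suitable highly twisted plats, some of which are alternating. Blair, Campisi, Taylor and Tomova \cite{BCTT20} bounded the distortion of such plats using bridge distance. Both bounds are at most a constant as soon as the knot has an essential Conway sphere. Pardon \cite{Par11} bounded distortion, and Lunel and de Mesmay \cite{LdM23} bounded treewidth, in terms of representativity. By a theorem of Kindred \cite{Kin18}, this invariant equals $2$ for all nontrivial alternating links. Gromov and Guth \cite{GG12} bounded conformal length using the volume and Cheeger constant of a hyperbolic branched cover. Husz\'ar, Spreer and Wagner \cite{HSW19} bounded the treewidth of closed non-Haken manifolds by their Heegaard genus. Finally, Vasudevan \cite{Vas25} proved that $\dist(T_{p,p+1}\#K)\gtrsim p$ for every knot $K$. Our method starts from the main idea of that paper.

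\subsection{The topological problem underlying the widths}

Each of the invariants above bounds the genus of the surfaces needed to sweep out $E(L)$. Treewidth and conformal length bound the genus of each component of a level surface. Pathwidth, trunk and tunnel number bound the complexity of the whole level surface. So we need to convert a sweepout of $E(L)$ by surfaces of small genus into a decomposition of $D$ along small cuts.

The difficulty is that a level surface can be compressible and very far from any standard position. It is not clear which part of the diagram should be regarded as lying inside it. Normalizing the surface in the usual way does not help, because it may then shrink away completely.

\subsection{Ideas in the proof}

In \cite{Vas25}, the part of a knot inside a ball is measured by an adjusted Euler characteristic of the subsurface that the ball cuts from a Seifert surface. This quantity can be localized to a chosen piece of the Seifert surface. It is additive over pieces, and it changes by a bounded amount when the subsurface undergoes a surgery. The monodromy of $T_{p,p+1}$ is then used to show that a sphere dividing it evenly meets the knot many times.

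An alternating link usually has no monodromy, but the measurement still makes sense on a checkerboard surface. We localize it to the individual black regions of the diagram. The levels of a sweepout meet the checkerboard surface in disjoint curves, so these curves can be tightened simultaneously. They cut each black region into polygons. In some of the polygons with negative adjusted Euler characteristic we place points, called centers. The centers are the vertices of a graph that has roughly the width of $D$, and the sweepout passes over only boundedly many of them at a time.

In place of the monodromy we use the decomposition of $E(L)$ into two polyhedra. A level surface can be made to meet the polyhedra in disks without ever being moved across a center. A Gauss--Bonnet count then bounds the total size of the disks that are not quadrilaterals. There may be arbitrarily many quadrilaterals, and the last step is to show that together they separate few adjacent centers.

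\subsection{Structure of the paper}

Section~\ref{alternating links} collects facts about graphs and alternating diagrams. Section~\ref{sweepouts} constructs sweepouts from triangulations and from embeddings. In Section~\ref{curves} we define the centers. In Section~\ref{level surfaces} we prove the main topological statement, which bounds the number of adjacent centers separated by a level surface. The theorems above are deduced in Section~\ref{proofs}.

\section{Alternating links}\label{alternating links}

\subsection{Layouts of graphs}

Graphs may have loops and parallel edges. Treewidth and pathwidth do not increase on passing to a minor.

\begin{definition}
A \emph{layout} of a graph $\Gamma$ is a map from its vertices to the nodes of a tree of maximum degree at most $3$. An edge of the tree \emph{cuts} an edge of $\Gamma$ if it separates the images of its ends. The layout has width at most $k$ if each node receives at most $k$ vertices and each edge of the tree cuts at most $k$ edges. The layout is \emph{linear} if the tree is a path.

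A \emph{carving} is a layout that is a bijection onto the leaves of a tree whose other nodes have degree $3$. An \emph{ordering} is a bijective linear layout.
\end{definition}

\begin{lemma}\label{layouts}
If $\Gamma$ has a layout of width $k$, then $\tw(\Gamma)\lesssim k$. If the layout is linear, then $\pw(\Gamma)\lesssim k$. Conversely, a graph $\Gamma$ of maximum degree at most $4$ has a carving of width $\lesssim\tw(\Gamma)$ and an ordering of width $\lesssim\pw(\Gamma)$.
\end{lemma}

\begin{proof}
Given a layout, let the bag at a node consist of the vertices placed there, together with the ends of all edges cut by a tree edge at that node. Each bag has size at most $7k$. The bags containing $v$ form the union of the paths from the image of $v$ to the images of its neighbors. So this is a tree decomposition.

The statement about carvings is \cite[Theorem 1]{Bie90}. For orderings, sort the vertices by their first bag in a path decomposition. An edge cut just after $v$ has its earlier end in the first bag of $v$. So there are at most $4(\pw(\Gamma)+1)$ such edges.
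\end{proof}

\subsection{The Tait graph}\label{tait graph}

Let $D$ be a reduced alternating diagram of $L$, with its regions colored black and white. The Tait graph $G$ is the plane graph with a vertex for each black region and an edge for each crossing. Its faces are the white regions, and $D$ is its medial graph. Since $D$ is reduced, $G$ has no loops or bridges.

The diagram is \emph{prime} if $G$ has no cut vertex. In that case every face of $G$ is bounded by a cycle. In general, each block of $G$ is the Tait graph of a prime reduced alternating diagram, and $L$ is a connected sum of the corresponding links.

A prime diagram is \emph{twist-reduced} if $G$ and its dual both have the following property.
\begin{itemize}
\item[(T)] Of the two disks bounded by any pair of parallel edges, at least one has no vertex in its interior.
\end{itemize}

\begin{lemma}\label{three connected}
We have $\tw(D)\lesssim\tw(G)$. If $\tw(G)\geq3$, then $G$ contains a subdivision of a $3$-connected simple graph $H_0$ with $\tw(H_0)=\tw(G)$.
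\end{lemma}

\begin{proof}
The least width of a carving of the medial graph of $G$ is twice the branchwidth of $G$ \cite[(7.2)]{ST94}. The branchwidth is at most $\tw(G)+1$ \cite[(5.1)]{RS91}. With Lemma~\ref{layouts}, this gives the first statement.

Among simple graphs of treewidth $\tw(G)$ that have a subdivision in $G$, let $H_0$ have the fewest vertices. It has at least four. The treewidth of two graphs glued along a clique is the larger of their treewidths, so $H_0$ is $2$-connected. Suppose two vertices $x,y$ separate it into $H_1$ and $H_2$. Each $H_i+xy$ has a subdivision in $H_0$ and has fewer vertices, and one of them has treewidth $\tw(G)$. This is a contradiction.
\end{proof}

\subsection{The polyhedral decomposition}

Suppose that $D$ is prime, and let $M=E(L)$. We use the standard decomposition of $M$ into two polyhedra $P_+$ and $P_-$; see \cite{Men83} and \cite[Sections 2 and 3]{Lac04}.

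\begin{itemize}
\item[(P1)] The boundary of each $P_\pm$ is a copy of the diagram sphere, with each crossing replaced by a small quadrilateral, called a \emph{boundary face}. The boundary faces tile $\partial M$.
\item[(P2)] Each black or white face of $P_+$ is glued to the same face of $P_-$, by a rotation taking each edge of $D$ on that face to the next one. The sense of rotation is the same for all white faces. The edges of $D$ are identified in fours, and form the \emph{crossing arcs} in $M$.
\item[(P3)] The black faces form the checkerboard surface $F\subset M$, which may be nonorientable. Its boundary $\lambda$ consists of one longitude on each torus of $\partial M$.
\end{itemize}

We name the black, white and boundary faces by the corresponding vertices, faces and edges of $G$. Faces of the same kind are never adjacent. Since $G$ has no loops and its faces are bounded by cycles, we also have:

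\begin{itemize}
\item[(P4)] Two faces of $P_\pm$ share at most one edge. A black face and a white face adjacent to the same boundary face meet it at a common vertex.
\end{itemize}

\subsection{Satellites}\label{satellites}

Let $L'$ be a winding number one satellite of $L$. Then $E(L')=M\cup Q$, where $Q$ has one component $Q_j$ for each torus $T_j$ of $\partial M$. Write $\lambda_j=\lambda\cap T_j$.

\begin{lemma}\label{extension}
The map $H_1(T_j)\to H_1(Q_j)$ is injective. There is a connected, two-sided, $\pi_1$-injective, properly embedded surface $\Sigma_j\subset Q_j$ with $\Sigma_j\cap T_j=\lambda_j$.
\end{lemma}

\begin{proof}
Let $\mu_j$ be the meridian of $T_j$. Winding number in the solid torus is a class in $H^1(Q_j)$ with values $0$ on $\mu_j$ and $1$ on $\lambda_j$. Linking number with a component of $L'$ that generates the homology of the solid torus is a class with value $\pm1$ on $\mu_j$. This proves injectivity.

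A combination of the two classes has values $1$ on $\mu_j$ and $0$ on $\lambda_j$. It is dual to a two-sided surface meeting $T_j$ exactly in $\lambda_j$. Among connected two-sided surfaces meeting $T_j$ in this way, let $\Sigma_j$ have the largest Euler characteristic. Compressing it and keeping the component containing $\lambda_j$ would increase the Euler characteristic. So $\Sigma_j$ is incompressible, and it is $\pi_1$-injective by the loop theorem.
\end{proof}

\section{Sweepouts}\label{sweepouts}

\subsection{Two widths of a $3$-manifold}

For a closed orientable surface $S$, let $\chi_-(S)$ be the sum of $\max\{0,-\chi\}$ over its components. A compression does not increase $\chi_-$, and adding a tube increases it by at most $2$.

\begin{definition}
A \emph{sweepout} of a compact orientable $3$-manifold $X$ is a Morse function $h:X\to[0,1]$ with distinct critical values, for which $\partial X=h^{-1}(1)$ is a regular level. Let $\omega(X)$ be the least $k$ such that some sweepout has $\chi_-(S)\leq k$ for every \emph{component} $S$ of every regular level. Define $\wlin(X)$ in the same way, with $S$ ranging over \emph{entire} regular levels.
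\end{definition}

These are variants of the width of Scharlemann and Thompson \cite{ScT94}. Giving a sweepout amounts to building $X$ one handle at a time. The regular levels are the boundaries of the intermediate stages.

\begin{lemma}\label{gluing}
Suppose $X$ is obtained from $X_1\amalg X_2$ by attaching $k$ one-handles, followed by two-handles and three-handles. Then
\begin{align*}
\omega(X)&\leq\max\{\omega(X_1),\ \omega(X_2),\ \chi_-(\partial X_1)+\chi_-(\partial X_2)+2k\},\\
\wlin(X)&\leq\max\{\wlin(X_1),\ \chi_-(\partial X_1)+\wlin(X_2)+2k\}.
\end{align*}
\end{lemma}

\begin{proof}
Build $X_1$, then build $X_2$, and then attach the remaining handles. In the last phase only the one-handles can increase $\chi_-$ of the boundary.
\end{proof}

\subsection{Sweepouts from triangulations}

In each line of the next proposition, the first inequality follows the method of \cite{HSW19}. The second is standard; see \cite{dMPSS19}.

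\begin{prop}\label{from triangulations}
For any link $L$,
\begin{align*}
\omega(E(L))&\lesssim\tw(E(L))\lesssim\tw(L),\\
\wlin(E(L))&\lesssim\pw(E(L))\lesssim\pw(L).
\end{align*}
\end{prop}

\begin{proof}
Take a triangulation and truncate all its vertices, so that its triangles become hexagons. The result is a manifold $X'$ bounded by tori and spheres, from which $E(L)$ is obtained by attaching three-handles. For a set $A$ of tetrahedra, let $X(A)$ be obtained from their truncations by making only the face pairings within $A$. It has a zero-handle for each tetrahedron of $A$ and a one-handle for each of these pairings. It has a two-handle for each interior edge that is surrounded by tetrahedra of $A$.

Suppose at most $k$ hexagons of $A$ are paired with tetrahedra outside $A$, and call them exposed. The rest of $\partial X(A)$ embeds in $\partial X'$. Consider a component of $\partial X(A)$ with $j$ exposed hexagons. Their union has at most $6j$ edges. So a regular neighborhood of it has $\chi\geq-6j$ and at most $12j$ boundary circles. Each complementary piece has genus at most one, so its Euler characteristic is at least minus its number of boundary circles. Hence $\chi_-(\partial X(A))\leq18k$.

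Now take a carving of the dual graph of width $k$, and merge the tetrahedra along its tree, starting at the leaves. At each step $X(A_1\cup A_2)$ is obtained from $X(A_1)\amalg X(A_2)$ by attaching at most $k$ one-handles and some two-handles. A single tetrahedron gives at most two one-handles. By Lemma~\ref{gluing}, $\omega(E(L))\lesssim k$. Adding the tetrahedra one at a time along an ordering of width $k$ gives $\wlin(E(L))\lesssim k$. By Lemma~\ref{layouts}, the first inequality in each line follows.

Given a diagram of $L$, suspend the dual decomposition of $S^2$ into quadrilaterals. This divides $S^3$ into octahedra, one for each crossing, glued along four disks each according to the edges of the diagram. Every octahedron contains the same one-crossing tangle. Fix a triangulation of the exterior of this tangle that restricts to the same symmetric triangulation on all four punctured disks. The copies glue to a triangulation of $E(L)$. In a tree or path decomposition of the diagram, replace each crossing by the tetrahedra of its octahedron. This gives the second inequality in each line.
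\end{proof}

\subsection{Sweepouts from embeddings}

The next argument is a form of the box cutting in \cite{Par11}; compare also \cite[Section 4]{GG12}.

\begin{prop}\label{from boxes}
If $\beta\subset\mathbb{R}^3$ is a polygonal link, then $\omega(E(\beta))\lesssim\conlength(\beta)$.
\end{prop}

\begin{proof}
Let $c=\conlength(\beta)$. A box with longest side $a$ lies in a ball of radius $a$, so it contains length at most $ca$ of $\beta$. Consider the cross sections perpendicular to the longest side and lying in its middle third. By averaging, a set of them of positive measure meet $\beta$ at most $3c$ times. Cut the box along a generic one.

Start with a cube containing $\beta$ in its interior, and cut repeatedly in this way. Each face of each resulting box lies in an earlier cut or misses $\beta$. So the boundary of each box meets $\beta$ at most $18c$ times. The diameters of the boxes tend to zero. We stop when each box meets at most two segments of $\beta$, and these are consecutive.

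Remove a thin neighborhood of $\beta$, and let $X(B)$ be what remains of the box $B$. Its boundary consists of a surface of genus at most $9c$ and some tori. A final box contains a planar tangle with at most two strands, so in that case $X(B)$ is a handlebody of genus at most two. If $B$ is cut into $B_1$ and $B_2$, then $X(B_1)$ and $X(B_2)$ are glued along a connected planar surface. This gluing attaches a single one-handle and some two-handles. The outside of the first cube is a three-handle. The proposition follows from Lemma~\ref{gluing}.
\end{proof}

Inscribing a polygon in a rectifiable link may change the link type. Since our lower bounds hold for satellites, the following will be enough.

\begin{lemma}\label{inscribed}
Every tame rectifiable link $\beta$ has a polygonal winding number one satellite $\beta'$ with $\conlength(\beta')\leq16\conlength(\beta)$.
\end{lemma}

\begin{proof}
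Let $c=\conlength(\beta)$, and fix a tubular neighborhood of $\beta$ with piecewise linear boundary. Divide $\beta$ into arcs with lengths in $[\varepsilon,2\varepsilon]$. Move the division points by less than $\varepsilon$ into general position, and join consecutive points by segments to form $\beta'$. For small $\varepsilon$, each component of $\beta'$ is homotopic to the corresponding component of $\beta$ inside the neighborhood.

If a segment meets $B(x,r)$, then its arc lies in $B(x,r+3\varepsilon)$. So at most $c(r+3\varepsilon)/\varepsilon$ segments meet $B(x,r)$. Each contributes length at most $\min\{4\varepsilon,2r\}$, and the total is at most $16cr$.
\end{proof}

\begin{prop}\label{from height}
For any link $L$, we have $\wlin(E(L))\leq\trunk(L)$ and $\wlin(E(L))\leq2t(L)$.
\end{prop}

\begin{proof}
Consider the part of $E(L)$ below a rising level sphere. It begins as a ball. It gains a one-handle at each minimum of $L$, a two-handle at each maximum, and finally a three-handle. When the sphere meets $L$ in $2m$ points, the boundary of this part consists of a surface of genus $m$ and some tori. This proves the first inequality. The second comes from a Heegaard splitting of genus $t(L)+1$.
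\end{proof}

\section{Curves on the checkerboard surface}\label{curves}

In this section and the next, $D$ is a prime reduced alternating diagram of $L$, and $M=E(L)$. We fix a manifold $X\supset M$, a properly embedded surface $\Sigma\subset X$, and a subgraph $H\subset G$, in one of two ways.

\begin{itemize}
\item[(A)] $X=M\cup Q$ is the exterior of a winding number one satellite of $L$, and $\Sigma=F\cup\bigcup_j\Sigma_j$ as in Section~\ref{satellites}. The graph $H$ is a subdivision of a $3$-connected simple graph.
\item[(B)] $X=M$, $Q$ is empty, $\Sigma=F$, and $D$ is twist-reduced. The graph $H$ is simple and $2$-connected, and has a vertex of degree at least $3$.
\end{itemize}

We also fix a sweepout $h$ of $X$.

\subsection{Tightening the level curves}

After composing $h$ with a small isotopy, we may assume that $h|_\Sigma$ is Morse, and that the critical values of $h$ and $h|_\Sigma$ are all distinct. Choose a regular value between each two consecutive critical values. We call the corresponding levels the \emph{chosen levels}. They divide $X$ into \emph{slabs}, each containing at most one critical point of $h$ or $h|_\Sigma$.

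The chosen levels meet $\Sigma$ in disjoint simple closed curves. Call such a curve trivial if it bounds a disk in $\Sigma$, and let $C$ be the union of the nontrivial ones. Every isotopy of $\Sigma$ supported in its interior extends to $X$, and we may compose $h$ with the extension. We use this freedom to minimize first $|C\cap\lambda|$, and then the number of intersections of $C$ with the crossing arcs. We call the arcs in which $C$ meets a black face \emph{chords}.

\begin{lemma}\label{tight}
The curves $C$ form no bigon with $\lambda$. The ends of each chord lie on distinct, nonadjacent edges of its black face.
\end{lemma}

\begin{proof}
Removing an innermost bigon with $\lambda$ would decrease $|C\cap\lambda|$. The edges of a black face are alternately crossing arcs and arcs of $\lambda$. So any other forbidden chord forms a bigon with a crossing arc, or cuts off a single corner. Push an innermost such chord across the crossing arc, sliding its end along $\lambda$ in the second case. This preserves $|C\cap\lambda|$ and decreases the number of intersections with the crossing arcs, which is a contradiction.
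\end{proof}

Cut $\Sigma$ along $C$, $\lambda$ and the crossing arcs, and call the resulting surfaces \emph{pieces}. A point where two of these curves cross is a corner of each adjacent piece. An end of a crossing arc is a corner of the two adjacent pieces in $F$, and is not a corner on the side of $\Sigma_j$. By a further isotopy, we put each disk bounded by a trivial curve in the interior of a piece.

\subsection{Adjusted Euler characteristic}

For a piece $R$ with $c(R)$ corners, let
$$\widehat\chi(R)=\chi(R)-\frac{c(R)}{4}.$$
This is the adjusted Euler characteristic of \cite[Section 3]{Vas25}. We need the following two properties.

\begin{lemma}\label{adjusted}
Every piece has $\widehat\chi(R)\leq0$. If $Y$ is a component of $\Sigma$ cut along $C$, then $\chi(Y)=\sum_{R\subset Y}\widehat\chi(R)$.
\end{lemma}

\begin{proof}
A piece with $\widehat\chi>0$ would be a disk with at most three corners. In a black face this is excluded by Lemma~\ref{tight}. A piece in $\Sigma_j$ has an even number of corners. It is not a bigon, by Lemma~\ref{tight}. It is not a disk without corners, since neither $\lambda_j$ nor a curve of $C$ bounds a disk in $\Sigma_j$.

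For the sum, give the pieces geodesic sides and right-angled corners. They fit together to give $Y$ a metric with geodesic boundary and no cone points. Now apply the Gauss--Bonnet theorem.
\end{proof}

\subsection{Centers}

A \emph{branch vertex} is a vertex of degree at least $3$ in $H$. For a branch vertex $x$ and an edge $e$ of $H$ at $x$, let $e^+$ be the next edge of $H$ clockwise around $x$.

\begin{definition}
The graph $H^\circ$ has a vertex $(x,e)$ for each branch vertex $x$ and each edge $e$ of $H$ at $x$. It has two kinds of edges. A \emph{corner edge} joins $(x,e)$ to $(x,e^+)$. A \emph{path edge} joins $(x,e)$ to $(y,e')$ whenever a path in $H$, with no branch vertex in its interior, leaves $x$ along $e$ and arrives at $y$ along $e'$.
\end{definition}

Let $H_0$ be obtained from $H$ by suppressing the vertices of degree two. Contracting the corner edges of $H^\circ$ gives $H_0$. Contracting the path edges gives the medial graph of $H_0$.

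\begin{construction}\label{centers}
We work on $\partial P_+$. For each vertex $(x,e)$ of $H^\circ$, the black face $x$ and the boundary face $e$ share an edge. Let $p(x,e)$ be the end of this edge that comes first clockwise around $x$. We call these corners of $x$ \emph{marked}. No two marked corners of $x$ are adjacent.

The chords divide $x$ into pieces, whose dual graph is a tree. In this tree, take the median of the pieces containing $p(x,e)$, $p(x,e^+)$ and $p(x,e^{++})$. Choose a point $z(x,e)$ in the interior of the median piece, outside the disks bounded by trivial curves. We choose these points to be distinct, and call them \emph{centers}.
\end{construction}

The centers obey a \emph{majority rule}: $z(x,e)$ lies on the same side of any chord of $x$ as at least two of $p(x,e)$, $p(x,e^+)$ and $p(x,e^{++})$.

\begin{lemma}\label{few centers}
A piece with four corners contains no center. Each slab contains at most $20$ centers.
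\end{lemma}

\begin{proof}
Let $R$ be a piece of the face $x$, where $x$ is a branch vertex. Sort the marked corners of $x$ into groups. A marked corner lying in $R$ is a group by itself. The marked corners beyond a given chord of $\partial R$, if there are any, form one group. The groups are intervals in the cyclic order, and there are at most $c(R)$ of them.

The center $z(x,e)$ lies in $R$ exactly when its three marked corners lie in three different groups. In that case $p(x,e)$ is the last member of its group. So $R$ contains at most $c(R)$ centers. Suppose $c(R)=4$. Since $x$ has at least six corners, $R$ has either two chords and no corner of $x$, or one chord and two adjacent corners of $x$. In both cases there are at most two groups, so $R$ contains no center. If $c(R)\geq5$, then $c(R)\leq5(c(R)-4)$. Thus every piece $R$ contains at most $-20\widehat\chi(R)$ centers.

Let $Y_0$ be a component of the intersection of $\Sigma$ with a slab, and suppose it contains a center. Then $Y_0$ does not lie in a disk bounded by a trivial curve. So the component $Y$ of $\Sigma$ cut along $C$ that contains $Y_0$ is obtained from $Y_0$ by attaching disks. By Lemma~\ref{adjusted}, $Y_0$ contains at most $-20\chi(Y)\leq-20\chi(Y_0)$ centers. The slab contains at most one critical point of $h|_\Sigma$. Hence at most one component $Y_0$ has negative Euler characteristic, and it has $\chi(Y_0)=-1$.
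\end{proof}

\section{Intersection of level surfaces with the polyhedra}\label{level surfaces}

\subsection{Statement of the main theorem in this section}

Let $S$ be a closed surface in the interior of $X$ that misses the centers. We say that $S$ \emph{cuts} an edge of $H^\circ$ if a generic path joining the two corresponding centers meets $S$ an odd number of times. Since $X\subset S^3$, this does not depend on the path.

\begin{theorem}\label{cut theorem}
Let $S$ be a union of components of a chosen level. In both settings \textup{(A)} and \textup{(B)}, $S$ cuts at most $240\,\chi_-(S)$ edges of $H^\circ$.
\end{theorem}

\subsection{Proof of Theorem~\ref{cut theorem}: topology}

The edges of $P_\pm$ divide a transverse curve $\gamma\subset\partial P_\pm$ into arcs, which we call its \emph{segments}. Let $\ell(\gamma)$ be their number. A segment \emph{returns} if both its ends lie on the same edge.

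\begin{prop}\label{standard form}
There is a closed surface $S^*$ that cuts the same edges of $H^\circ$ as $S$ and has the following properties.
\begin{enumerate}
\item $S^*\cap\Sigma=S\cap C$, and $S^*$ meets $P_+$ and $P_-$ in disks.
\item No segment in a boundary face returns to an edge shared with a white face.
\item The boundary $\gamma$ of each disk has $\ell(\gamma)\geq4$, and $\sum_\gamma(\ell(\gamma)-4)\leq4\chi_-(S)$.
\end{enumerate}
\end{prop}

The surface $S^*$ need not be normal, since white segments may return. Removing such segments would move the surface across $\Sigma$, and possibly across centers. The sum in (3) is the combinatorial area of Casson and Lackenby \cite{Lac00}.

\begin{proof}
Make $S$ transverse to the faces and edges of the polyhedra, keeping $S\cap\Sigma$ fixed. Then carry out the following steps in order, always working with an innermost curve or arc.
\begin{itemize}
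\item[(i)] Compress along disks in $\Sigma$ to remove the trivial curves.
\item[(ii)] Compress to remove the circles of intersection with $\partial M$ that bound disks in $\partial M-\lambda$.
\item[(iii)] Push any segment that violates (2) across the edge to which it returns. This is an isotopy supported away from $\Sigma$, and it decreases the number of intersections with the edges in $\partial M$.
\item[(iv)] Compress to remove the circles of intersection lying inside white faces.
\item[(v)] Compress in the interiors of $P_\pm$ until only disks and spheres remain there. Discard all spheres lying in the interior of $P_\pm$ or of $Q$.
\end{itemize}
Call the result $S^*$. The compressions and isotopies take place in balls containing no center, and the discarded spheres do not separate centers. So $S^*$ cuts the same edges as $S$. Also $\chi_-(S^*)\leq\chi_-(S)$, and (1) and (2) hold. In particular, every black segment is a chord.

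No curve $\gamma$ lies in a single face, and consecutive segments lie in faces of different kinds. If $\ell(\gamma)=2$, then both segments return, by (P4). This is excluded by Lemma~\ref{tight} if one of them is black, and by (2) otherwise. If $\ell(\gamma)=3$, then $\gamma$ visits one face of each kind, and by (P4) it encircles a vertex. Its chord then joins adjacent edges, contrary to Lemma~\ref{tight}. So $\ell(\gamma)\geq4$.

We claim that no component of $S^*\cap Q_j$ is a disk. Suppose $\Delta$ is one. By Lemma~\ref{extension}, $\partial\Delta$ bounds a disk in $T_j$. By step (ii), it therefore meets $\lambda_j$. A circle of $\Delta\cap\Sigma_j$ would be trivial, because $\Sigma_j$ is $\pi_1$-injective. So $\Delta\cap\Sigma_j$ is a nonempty union of arcs. An outermost arc $\alpha$ cuts a disk from $\Delta$, whose boundary is the union of $\alpha$ and an arc $\alpha'\subset T_j$. Since $\Sigma_j$ is two-sided, $\alpha'$ leaves $\lambda_j$ and comes back on the same side. Hence $\alpha'$, and with it $\alpha$, is homotopic in $Q_j$ into $\lambda_j$ relative to its ends. By $\pi_1$-injectivity, $\alpha$ forms a bigon with $\lambda_j$ in $\Sigma_j$. This contradicts Lemma~\ref{tight}, and proves the claim.

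It follows that $\chi(S^*\cap Q)\leq0$, so $\chi(S^*\cap M)\geq\chi(S^*)\geq-\chi_-(S)$. The disks give a cell structure on $S^*\cap M$. Four corners meet at each interior vertex, and two meet at each boundary vertex. Therefore
$$\chi(S^*\cap M)=\sum_\gamma\Big(1-\frac{\ell(\gamma)}{4}\Big),$$
and (3) follows.
\end{proof}

From now on, a \emph{curve} is the boundary of one of the disks of $S^*$ in $P_\pm$. A \emph{square} is a curve with four segments. Let $N$ be the total number of segments of all curves that are not squares. Since $\ell\leq5(\ell-4)$ for $\ell\geq5$,
\begin{equation}\label{N bound}
N\leq20\,\chi_-(S).
\end{equation}

\subsection{Proof of Theorem~\ref{cut theorem}: combinatorics}

We draw each edge of $H^\circ$ as a path on $\partial P_+$ between its two centers. A corner edge at $x$ is drawn inside the face $x$. A path edge from $(x,e)$ to $(y,e')$ first runs inside $x$ from $z(x,e)$ to $p(x,e)$. It then follows the boundary faces and black faces along the corresponding path of $H$ to $p(y,e')$, and runs inside $y$ to $z(y,e')$.

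A segment on $\partial P_+$ \emph{flips} an edge of $H^\circ$ if it crosses the drawn path an odd number of times. So $S^*$ cuts an edge exactly when an odd number of segments flip it. We call a curve on $\partial P_+$ \emph{negligible} if all centers lie on one side of it. The segments of a negligible curve flip each edge an even number of times in total.

\begin{lemma}\label{flips}
Each segment flips at most four edges of $H^\circ$.
\end{lemma}

\begin{proof}
No drawn path enters a white face. At most one passes through a given boundary face, or through a given black face that is not a branch vertex. Now consider a chord in the face of a branch vertex $x$. If it flips the path edge at $(x,e)$, then by the majority rule it separates $p(x,e)$ from $p(x,e^+)$. If it flips the corner edge from $(x,e)$ to $(x,e^+)$, then it separates $p(x,e^+)$ from $p(x,e^{++})$. Indeed, otherwise both centers would lie on the same side as these two corners. A chord separates at most two pairs of consecutive marked corners, so the lemma follows.
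\end{proof}

A square is \emph{degenerate} if it visits some face twice. Two chords are \emph{parallel} if they join the same two edges of the same black face. All pieces between two parallel chords have four corners. By Lemma~\ref{few centers}, no center lies between them.

\begin{lemma}\label{degenerate}
A degenerate square has two opposite segments that return. If it lies on $\partial P_+$, then it is negligible.
\end{lemma}

\begin{proof}
The two segments in the repeated face are opposite. By (P4) the other two return, so they are not black. They return to different edges. Otherwise all four segments would return, contrary to Lemma~\ref{tight} and Proposition~\ref{standard form}(2). So the square bounds a disk made of a strip in the repeated face and two bigons in faces that are not black. If the strip is black, it lies between parallel chords. Hence the disk contains no center.
\end{proof}

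\begin{lemma}\label{squares A}
In setting \textup{(A)}, every square on $\partial P_+$ is negligible.
\end{lemma}

\begin{proof}
Let $\gamma$ be a nondegenerate square. Suppose first that it visits a black face, a boundary face, a white face and a boundary face, in that order. By (P4), it encircles the edge shared by the black face and the white face. At most one end of that edge is marked. By the majority rule, $\gamma$ encloses no center.

In all other cases, each segment of $\gamma$ in a boundary face joins two black faces or two white faces. Regard $G$ as a topological space. Let $\Pi\subset G$ consist of the vertices whose black faces $\gamma$ visits, and the midpoints of the edges whose boundary faces $\gamma$ crosses from white to white. The corresponding segments are pairwise nonconsecutive, so $|\Pi|\leq2$.

Since $H_0$ is $3$-connected, the branch vertices outside $\Pi$ all lie in one component $U$ of $G-\Pi$. We claim that, at each branch vertex $x$, all but at most one of the open half-edges of $H$ lie in $U$. This is clear if $x\notin\Pi$. Suppose $x\in\Pi$. Since $H_0$ is simple, the paths of $H$ from $x$ to the neighboring branch vertices are disjoint apart from $x$. The other point of $\Pi$ lies on at most one of them, which proves the claim.

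A half-edge of $e$ at $x$ corresponds to the edge of $P_+$ shared by $x$ and $e$. If $\gamma$ meets this edge, then it crosses the face $e$ from black to black. In that case both ends of $e$ are in $\Pi$, and $e$ misses $U$. So $\gamma$ misses all the edges of $P_+$ corresponding to half-edges in $U$. It also misses the black face of each vertex in $U$, and the boundary face of each edge whose midpoint is in $U$. As $U$ is connected, all these edges and faces lie on one side of $\gamma$.

Thus all but at most one of the marked corners of each branch vertex lie on this side. Since $\gamma$ has at most one chord in any black face, the majority rule puts every center on this side as well.
\end{proof}

In setting (A), Lemmas~\ref{flips} and \ref{squares A} show that $S^*$ cuts at most $4N$ edges. By \eqref{N bound}, this proves Theorem~\ref{cut theorem} in that setting.

We turn to setting (B). Here a single square can separate centers, and we must show that the contributions of most such squares cancel. The curves now miss the boundary faces, so their segments are alternately black and white. The strip between two parallel chords contains no center and meets no boundary face. Hence \emph{parallel chords flip the same edges}.

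By Lemma~\ref{degenerate}, the white segments of a degenerate square return. Those of a nondegenerate square do not. So a nondegenerate square is glued along each white segment either to another nondegenerate square or to a curve that is not a square. The nondegenerate squares therefore form \emph{chains}, which alternate between $P_+$ and $P_-$. A chain is either cyclic, or it is open and both its ends are glued to curves that are not squares. There are at most $N/2$ open chains.

A white segment is \emph{short} if it joins consecutive edges of $D$ around its face, so that it cuts off a single crossing. The gluing preserves this property.

\begin{lemma}\label{short squares}
A nondegenerate square on $\partial P_+$ with two short white segments is negligible.
\end{lemma}

\begin{proof}
Let $x$ and $y$ be the black faces that the square visits. The short segments cut off crossings $e$ and $e'$, each joining $x$ to $y$. If $e=e'$, then the square encircles this crossing. If $e\neq e'$, push the short segments onto the crossings. This moves the square to the cycle $e\cup e'$ of $G$ without passing over any other black face, and we can apply (T).

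In either case, the square bounds a disk that meets no black face except $x$ and $y$. Every crossing in this disk joins $x$ to $y$, and at most one of them belongs to $H$. So the disk contains at most one marked corner of $x$ and at most one of $y$. By the majority rule, it contains no center.
\end{proof}

The next proof adapts Lackenby's analysis of annuli in the complement of a checkerboard surface \cite[Lemma 7 and Theorem 14]{Lac04}.

\begin{lemma}\label{chains}
In any chain, consider the chords of those squares on $\partial P_+$ that are not negligible. There is a set of at most four chords such that every edge of $H^\circ$ flipped an odd number of times by the former chords is flipped by a chord in this set. For a cyclic chain, the set may be taken to be empty.
\end{lemma}

\begin{proof}
Suppose that all gluings within the chain are along short segments. By Lemma~\ref{short squares}, only the first and last squares of an open chain can fail to be negligible. We take their chords.

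Otherwise, two consecutive squares $\gamma$ and $\delta$ are glued in a white face $f$ along a segment that is not short. Draw both squares on the diagram sphere. Say $\gamma$ visits $x,f,y,f'$ and $\delta$ visits $x',f,y',f''$. By (P2), the segment of $\delta$ in $f$ is that of $\gamma$ rotated by one step. Since it is not short, the ends of the two segments lie on four distinct edges and alternate around $f$. By (P4), the faces $x,x',y,y'$ are distinct.

The closed curves $\gamma$ and $\delta$ cross an odd number of times in $f$. So they also cross an odd number of times in another common face, which can only be $f'=f''$. Their ends in $f'$ then lie on four distinct edges and alternate. Hence their segments in $f'$ are not short either. Continuing along the chain, we find that all its squares visit $f$ and $f'$, and that none has a short segment.

Let $x_i$, for $i\in\mathbb{Z}/n$, be the black faces adjacent to both $f$ and $f'$. Number them around $f$ in the sense of the rotation from $P_+$ to $P_-$. By planarity, they occur around $f'$ in the opposite sense. Write $[a,b]$ for a square visiting $x_a,f,x_b,f'$. Follow the chain in the direction in which it leaves $P_+$ through $f$ and leaves $P_-$ through $f'$. By (P2), each step takes $[a,b]$ to $[a+1,b+1]$. So the successive squares on $\partial P_+$ have the form
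$$\gamma_i=[a+2i,\ b+2i],\qquad b-a\not\equiv0,\pm1 \pmod n.$$

If the chain is open and has only one square on $\partial P_+$, we take its two chords. Otherwise, two successive squares $\gamma_i$ and $\gamma_{i+1}$ are disjoint or equal, so their segments in $f$ do not cross. This forces $b-a\equiv\pm2$. Exchanging $a$ and $b$ if necessary, we have $b=a+2$. Then the second chord of $\gamma_i$ and the first chord of $\gamma_{i+1}$ both lie in $x_{a+2i+2}$, and both run from $f$ to $f'$. By (P4) they are parallel, so they flip the same edges.

In an open chain, this pairs off all but two of the chords on $\partial P_+$, and we take these two. In a cyclic chain, the disks form a closed band in $S^*$, with the first chords along one edge and the second chords along the other. Since $S^*$ is orientable, the band is not a M\"obius band. So the labels first and second are consistent around the chain, and all the chords on $\partial P_+$ pair off. Omitting the negligible squares does not change any parity, and the lemma follows.
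\end{proof}

Thus, in setting (B), every edge cut by $S^*$ is flipped by a segment of a curve that is not a square, or by one of at most $4\cdot N/2$ further chords. By Lemma~\ref{flips}, at most $12N$ edges are cut. Together with \eqref{N bound}, this completes the proof of Theorem~\ref{cut theorem}.

\section{Proofs of the main theorems}\label{proofs}

\subsection{From sweepouts to layouts}

\begin{prop}\label{sweepout to layout}
In both settings, $\tw(H^\circ)\lesssim\omega(X)$ and $\pw(H^\circ)\lesssim\wlin(X)$.
\end{prop}

\begin{proof}
Let $h$ realize $\omega(X)$. Form a graph with a node for each component of each slab, and an edge for each component of each chosen level. Every closed connected surface in $S^3$ separates, so this graph is a tree. Each slab contains at most one critical point of $h$, so the nodes have degree at most $3$. Send the vertex $(x,e)$ of $H^\circ$ to the node containing $z(x,e)$. By Lemma~\ref{few centers} and Theorem~\ref{cut theorem}, this layout has width at most $\max\{20,240\,\omega(X)\}$.

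If instead $h$ realizes $\wlin(X)$, use a node for each entire slab and an edge for each entire chosen level. This gives a linear layout of width at most $\max\{20,240\,\wlin(X)\}$. Now apply Lemma~\ref{layouts}.
\end{proof}

\begin{theorem}\label{lower bounds}
Let $D$ be a reduced alternating diagram of $L$.
\begin{enumerate}
\item For every winding number one satellite $L'$ of $L$, we have $\tw(D)\lesssim\omega(E(L'))$.
\item If $D$ is prime and twist-reduced, then $\pw(D)\lesssim\wlin(E(L))$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), we may assume $\tw(G)\geq3$, by Lemma~\ref{three connected}. That lemma gives a subdivision $H\subset G$ of a $3$-connected simple graph $H_0$. It lies in one block of $G$, which corresponds to a summand $L_0$ of $L$. The link $L$ is a winding number one satellite of $L_0$, and hence so is $L'$. We are in setting (A) for $L_0$, with $X=E(L')$. Since $H_0$ is a minor of $H^\circ$,
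$$\tw(D)\lesssim\tw(G)=\tw(H_0)\leq\tw(H^\circ)\lesssim\omega(E(L')).$$

For (2), a class of parallel edges of $G$ divides the sphere into disks. By (T), at most one of these contains a vertex in its interior. So the class is a twist region, that is, a row of crossings joined by white bigons. Let $H\subset G$ contain one edge from each class. If $H$ is a single edge or a cycle, then $D$ is the standard diagram of a $(2,n)$ torus link or a pretzel link. Listing its crossings one twist region after another gives an ordering of bounded width.

Otherwise we are in setting (B). The medial graph $D_0$ of $H_0$ is a minor of $H^\circ$ and is $4$-regular. By Proposition~\ref{sweepout to layout} and Lemma~\ref{layouts}, it has an ordering of width $\lesssim\wlin(E(L))$. The graph $D$ is obtained from $D_0$ by replacing each vertex with the row of twist regions along the corresponding path of $H$. Such a row is joined to the rest of $D$ by four edges. Listing its crossings one twist region after another cuts at most four of its own edges at a time. Substituting these lists into the ordering of $D_0$ increases the width by at most $8$. So $\pw(D)\lesssim\wlin(E(L))$.
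\end{proof}

\subsection{From layouts to embeddings}

\begin{prop}\label{convol upper}
If $D$ is a reduced diagram of $L$, then $\conlength(L)\lesssim\tw(D)$.
\end{prop}

\begin{proof}
The graph $D$ has no loops or cut vertices. By \cite[(5.1)]{ST94}, such a graph has a carving of least width in which both sides of every cut are connected. Let $k\lesssim\tw(D)$ be this width. As in \cite[Section 2]{dMPSS19}, the cuts are realized by disjoint circles in $S^2$, each crossing every edge at most once. These circles divide $S^2$ into disks containing one crossing and pairs of pants containing none. Each pair of pants contains at most $3k/2$ arcs of $D$, and each arc joins two different boundary circles.

As a model pair of pants, take the unit disk minus the two disks of radius $1/4$ centered at $(\pm1/2,0)$. Fix three disjoint smooth bands in it, one for each pair of boundary circles. Up to homeomorphism, any arc system as above runs along these bands. In collars of the boundary circles, let the arcs spiral linearly, by at most two turns, so that their ends are equally spaced. Each arc then has length at most $C_0\min\{r,1\}$ in any disk of radius $r$, with $C_0$ universal.

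Now redraw $D$ in the plane. Draw one of the crossing disks outside the unit circle, using a fixed bounded picture. Inside, insert scaled copies of the model recursively, rotating each copy so that the ends match. Draw each of the other crossing disks with two perpendicular diameters. Call the pants and crossing disks \emph{cells}. Each circle has at most two circles immediately inside it, with one quarter of its radius. So the total length inside a circle of radius $\rho$ is $O(k\rho)$.

Two nonadjacent cells are at distance at least $1/16$ of the larger radius. So a disk of radius $r$ meets at most two cells of radius greater than $32r$, apart from the outer one. These cells contribute length $O(kr)$. The remaining cells that it meets lie inside boundedly many circles of radius at most $32r$, and they also contribute $O(kr)$. Finally, lift the overstrand in each crossing disk by a bump of slope at most one. This gives a representative of $L$ with conformal length $O(k)$.
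\end{proof}

\begin{prop}\label{trunk upper}
If $D$ is a reduced diagram of $L$, then $\trunk(L)\lesssim\pw(D)$.
\end{prop}

\begin{proof}
Number the crossings by an ordering of width $k\lesssim\pw(D)$. Near the $i$th crossing, define $u$ to be an affine function with values close to $i$ that is nonconstant on both strands. Extend $u$ over each edge joining crossings $i<j$, with values in $(i-\frac12,j+\frac12)$ and at most two turning points. Then extend $u$ over $S^2$, and perturb it to a Morse function with distinct critical values. Each level of $u$ meets $D$ in $O(k)$ points.

The Reeb graph of $u$ is a tree. Embed it in $\mathbb{R}^3$ so that $u$ becomes the height. The boundary of a suitable thin neighborhood is a sphere $Z$ whose height function has the same Reeb graph and the same critical values. The two spheres are assembled in the same pattern from disks, annuli and pairs of pants carrying standard functions. So some diffeomorphism $S^2\to Z$ carries $u$ to the height. Transfer $D$ to $Z$, and push the strands slightly apart at the crossings. Every smooth sphere in $\mathbb{R}^3$ is standard, so this gives a representative of $L$. It meets each horizontal plane in $O(k)$ points.
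\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{main satellite}]
By Theorem~\ref{lower bounds}(1) and Proposition~\ref{from triangulations},
$$\tw(D)\lesssim\omega(E(L'))\lesssim\tw(E(L'))\lesssim\tw(L').$$
Let $\beta$ be a rectifiable representative of $L'$, and let $\beta'$ be given by Lemma~\ref{inscribed}. Then $\beta'$ is again a winding number one satellite of $L$. By Theorem~\ref{lower bounds}(1) and Proposition~\ref{from boxes},
$$\tw(D)\lesssim\omega(E(\beta'))\lesssim\conlength(\beta')\lesssim\conlength(\beta).$$
Suppose $\beta$ is a knot. Any two of its points in a ball of radius $r$ are within distance $2r\dist(\beta)$ along $\beta$. Hence $\conlength(\beta)\leq4\dist(\beta)$, as in \cite[Lemma 4.1]{GG12}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main tree}]
The lower bounds are the case $L'=L$ of Theorem~\ref{main satellite}. For the upper bounds, $\tw(E(L))\lesssim\tw(L)\leq\tw(D)$ by Proposition~\ref{from triangulations}, and $\conlength(L)\lesssim\tw(D)$ by Proposition~\ref{convol upper}.
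\end{proof}

\begin{proof}[Proof of Theorem~\ref{main path}]
By Theorem~\ref{lower bounds}(2) and Proposition~\ref{from triangulations},
$$\pw(D)\lesssim\wlin(E(L))\lesssim\pw(E(L))\lesssim\pw(L)\leq\pw(D).$$
By Propositions~\ref{from height} and \ref{trunk upper}, we also have $\wlin(E(L))\leq\trunk(L)\lesssim\pw(D)$ and $\wlin(E(L))\leq2t(L)$.
\end{proof}

\begin{thebibliography}{dMPSS19}

\bibitem[BCTT20]{BCTT20} R. Blair, M. Campisi, S. A. Taylor and M. Tomova. Distortion and the bridge distance of knots. \emph{J. Topol.}, 13:669--682, 2020.

\bibitem[Bie90]{Bie90} D. Bienstock. On embedding graphs in trees. \emph{J. Combin. Theory Ser. B}, 49:103--136, 1990.

\bibitem[dMPSS19]{dMPSS19} A. de Mesmay, J. Purcell, S. Schleimer and E. Sedgwick. On the tree-width of knot diagrams. \emph{J. Comput. Geom.}, 10(1):164--180, 2019.

\bibitem[GG12]{GG12} M. Gromov and L. Guth. Generalizations of the Kolmogorov--Barzdin embedding estimates. \emph{Duke Math. J.}, 161:2549--2603, 2012.

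\bibitem[Gro83]{Gro83} M. Gromov. Filling Riemannian manifolds. \emph{J. Differential Geom.}, 18:1--147, 1983.

\bibitem[HSW19]{HSW19} K. Husz\'ar, J. Spreer and U. Wagner. On the treewidth of triangulated 3-manifolds. \emph{J. Comput. Geom.}, 10(2):70--98, 2019.

\bibitem[Kin18]{Kin18} T. Kindred. Alternating links have representativity 2. \emph{Algebr. Geom. Topol.}, 18:3339--3362, 2018.

\bibitem[Lac00]{Lac00} M. Lackenby. Word hyperbolic Dehn surgery. \emph{Invent. Math.}, 140:243--282, 2000.

\bibitem[Lac04]{Lac04} M. Lackenby. The volume of hyperbolic alternating link complements. With an appendix by I. Agol and D. Thurston. \emph{Proc. London Math. Soc.}, 88:204--224, 2004.

\bibitem[LdM23]{LdM23} C. Lunel and A. de Mesmay. A structural approach to tree decompositions of knots and spatial graphs. In \emph{39th International Symposium on Computational Geometry}, 2023. arXiv:2303.07982.

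\bibitem[Men83]{Men83} W. Menasco. Polyhedra representation of link complements. In \emph{Low-dimensional topology}, Contemp. Math. 20, pages 305--325, 1983.

\bibitem[MM03]{MM03} J. A. Makowsky and J. P. Mari\~no. The parametrized complexity of knot polynomials. \emph{J. Comput. System Sci.}, 67:742--756, 2003.

\bibitem[Oza10]{Oza10} M. Ozawa. Waist and trunk of knots. \emph{Geom. Dedicata}, 149:85--94, 2010.

\bibitem[Par11]{Par11} J. Pardon. On the distortion of knots on embedded surfaces. \emph{Ann. of Math.}, 174:637--646, 2011.

\bibitem[RS91]{RS91} N. Robertson and P. D. Seymour. Graph minors. X. Obstructions to tree-decomposition. \emph{J. Combin. Theory Ser. B}, 52:153--190, 1991.

\bibitem[ScT94]{ScT94} M. Scharlemann and A. Thompson. Thin position for 3-manifolds. In \emph{Geometric topology}, Contemp. Math. 164, pages 231--238, 1994.

\bibitem[ST94]{ST94} P. D. Seymour and R. Thomas. Call routing and the ratcatcher. \emph{Combinatorica}, 14:217--241, 1994.

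\bibitem[Vas25]{Vas25} S. Vasudevan. Knot distortion via curve combinatorics. arXiv:2510.01095, 2025.

\end{thebibliography}

\end{document}
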